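\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\mH}{\mathrm{H}}
\newcommand{\RG}{\mathrm{R}\Gamma}
\newcommand{\MT}{\mathrm{MTSO}(2)}
\newcommand{\gp}{\mathrm{gp}}

\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\pt}{pt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Symp}{Symp}

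\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}

\begin{document}
\title{A Madsen--Weiss theorem for classical Chern--Simons theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove a converse to the AKSZ construction: in a range of degrees growing linearly with the genus, the diffeomorphism-equivariant shifted forms on the character stack of a closed surface are freely generated by transgressions from $\B G$, for every semisimple group $G$. This rests on a computation of the stable cohomology of mapping class groups with coefficients in algebraic functions on representation varieties of connected reductive groups. The answer is the ring of Miller--Morita--Mumford classes tensored with the invariant functions, which for simply connected $G$ are the functions of the group-valued moment map. The stable range does not depend on $G$.
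\end{abstract}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

\subsection{}

The purpose of this paper is to determine how much of the geometry of a character stack is produced by the AKSZ construction.

Let $G$ be a complex reductive group and $S$ a closed oriented surface of genus $g\geq 2$. Classical Chern--Simons theory attaches to $S$ the character stack $\Loc_G(S)=\Map(S_\B,\B G)$. Its symplectic form is obtained by pulling back a form from $\B G$ and integrating over $S$ \cite{PTVV}. The same operation defines a topological field theory \cite{Ca}, \cite{CHS}. Safronov \cite{Sa} showed that it recovers the quasi-Hamiltonian formalism of \cite{AMM} and used it to construct prequantizations.

Anything built in this way is equivariant under the diffeomorphisms of $S$. One may ask whether there are equivariant structures which do \emph{not} come from $\B G$. This is a global question: it concerns the cohomology of the mapping class group with coefficients in infinite-dimensional representations. We will show that for functions, forms and closed forms there are no such structures once the genus is large.

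\subsection{}

Suppose $G$ is semisimple and fix a topological type $z\in\pi_1(G)$. Equivariant forms are forms on the quotient stack
\[\cM=[\Loc^z_G(S)/\Diff^+(S)].\]
An invariant polynomial $c\in\Sym^m(\g^*)^G$ is a closed $m$-form of degree $m$ on $\B G$. If $e$ is the equivariant Euler class of the tangent bundle of $S$, we can form the transgressions
\[\kappa_{i,c}=\int_S e^i\ev^*c\ \in\ \mH^{m+2i-2}(\cM,\wedge^m\bL_\cM).\]
For $m=0$ these are the Miller--Morita--Mumford classes, and for $m=2$, $i=0$ they include the symplectic forms.

Our main result on forms (Theorem \ref{thm:forms}) is that \emph{the map
\[\Sym\Bigl(\bigoplus_{m+i\geq 2} e^i\otimes\Sym^m(\g^*)^G\Bigr)\longrightarrow\bigoplus_{p,q}\mH^q(\cM,\wedge^p\bL_\cM)\]
is an isomorphism in all bidegrees with $g\geq 4(p+q)+4$}. There is a parallel statement for closed forms. For trivial $G$ one recovers the Mumford conjecture, proved by Madsen and Weiss \cite{MW}.

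Two consequences appear for $g\geq 12$. First, transgression identifies the space of 2-shifted symplectic structures on $\B G$ with the space of equivariant symplectic structures on $\Loc^z_G(S)$. Second, the character stack together with its mapping class group action is rigid.

\subsection{Quasi-Hamiltonian spaces}

The statement for closed surfaces is deduced from one for surfaces with boundary. Let $\Mod_g$ be the mapping class group of a genus $g$ surface with one boundary circle. It acts on the quasi-Hamiltonian space $G^{2g}$ preserving the moment map
\[\mu(a_1,b_1,\dots,a_g,b_g)=[a_1,b_1]\cdots[a_g,b_g].\]
For simply connected $G$ we prove (Theorem \ref{thm:one}) that \emph{the map
\[\C[\kappa_1,\kappa_2,\dots]\otimes\cO(G)\longrightarrow\mH^*(\Mod_g,\cO(G^{2g})),\qquad \kappa\otimes f\mapsto\kappa\cdot\mu^*f,\]
is an isomorphism in degrees $q$ with $g\geq 4q+1$}. So, up to tautological classes, the moment map generates the derived invariants of the mapping class group. Theorem \ref{thm:main} extends this to all connected reductive groups, to any number of boundary circles and to fibers of the moment map over central elements. Reductivity cannot be dropped: for the additive group the coefficients contain $\mH_1$ of the surface as a summand, and there is a nonzero class in degree one \cite{Mo}.

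In degree zero the result is an algebraic form of the ergodicity theorems of Goldman \cite{Go} and Pickrell--Xia \cite{PX}, and we use the latter as an input. The higher groups arose in Andersen's work on equivariant star products \cite{An}. Andersen and Villemoes \cite{AV1} proved that $\mH^1$ with coefficients in algebraic functions on the $\mathrm{SL}_2$ character variety vanishes, using the basis of multicurves; see \cite{AV2} for the abelian case. Their theorem holds for all $g\geq 2$, whereas in degree one we need $g\geq 8$ for closed surfaces. We do not know of an earlier computation for semisimple groups of higher rank, or for any semisimple group in degrees above one. We make no claim that our range is optimal.

The stable \emph{singular} cohomology of universal moduli spaces of flat bundles has been studied in \cite{CM}, \cite{CGK} and \cite{BJLPZ}. It corresponds to the abutment of the Hodge--de Rham spectral sequence of $\cM$. As $\cM$ is not proper, it gives no upper bound on the groups considered here.

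\subsection{Homological stability}

The usual twisted stability theorems \cite{RWW}, \cite{MPPRW} concern polynomial coefficient systems, and $\cO(G^{2g})$ is not one of them. We borrow instead an idea of Ellenberg, Venkatesh and Westerland \cite{EVW} from their study of Hurwitz spaces: the rows of the stability spectral sequence are Koszul-type complexes, and stability in degree zero propagates to all degrees. Here it also shows that the stable cohomology is a translation-invariant vector bundle on the target of the moment map.

To find the fiber of this bundle we apply the theorem of Galatius and Randal-Williams \cite{GRW} on surfaces in a background space to all the spaces $\B G(A)$ at once, where $A$ runs over commutative algebras. The homology of an individual discrete group $G(A)$ is very complicated. However, the prestack $A\mapsto \B G(A)$ has no higher cohomology with coefficients in $\cO$, and stability allows us to transfer this vanishing to the associated infinite loop space.

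We work over $\C$. Our conventions for shifted forms are those of \cite{PTVV} and \cite{Sa}: $\Omega^{p,cl}(Y,n)$ is the complex of closed $p$-forms of degree $n$, and $\Symp(Y,n)$ is the space of $n$-shifted symplectic structures. Limits, colimits and quotients of spaces and complexes are understood in the homotopical sense.

\subsection{Structure of the paper}

Section 1 introduces representation varieties and computes the invariant functions on them. In section 2 we prove stability for surfaces with one boundary circle, and in section 3 we identify the stable groups. Section 4 passes to arbitrary surfaces by cutting along arcs and handles. In section 5 we compute the equivariant forms on the character stack and derive the statements on symplectic structures and rigidity.

\section{Representation varieties}

Until section \ref{sect:reductive} we assume that $G=G'\times T$, where $G'$ is semisimple and simply connected and $T$ is a torus.

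\subsection{General definition}

\begin{defn}
A \textit{marked surface} is a compact connected oriented surface $\Sigma$ with nonempty boundary and a base point on every boundary circle. Each circle is declared to be either \textit{free} or \textit{fixed}, and each fixed circle is labeled by an element of the center of $G'$.
\end{defn}

Let $R(\Sigma)$ be the affine scheme of $G$-local systems on $\Sigma$, trivialized at the base points, whose holonomy around every fixed circle equals its label. The mapping class group $\Mod(\Sigma)=\pi_0\Diff(\Sigma,\partial\Sigma)$ acts on $V(\Sigma)=\cO(R(\Sigma))$. If there are $b$ free circles, their holonomies give the invariant moment map
\[\mu\colon R(\Sigma)\longrightarrow B(\Sigma)=\{(c_1,\dots,c_b)\in G^b\mid c_1\cdots c_b\in G'\}.\]
For $b=0$ the variety $B(\Sigma)$ is a point.

\subsubsection{Example}

Let $\Sigma_g$ be the surface of genus $g$ with a single boundary circle, which is free. Write $\Mod_g=\Mod(\Sigma_g)$, $V_g=V(\Sigma_g)$ and $X=G\times G$. Then $R(\Sigma_g)=X^g$, and $\mu\colon X^g\rightarrow G'$ is the product of commutators. We will use the following facts.
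\begin{itemize}
\item The map $\mu\colon X^g\rightarrow G'$ is surjective for $g\geq 1$ \cite{Re}.
\item It is flat for $g\geq 2$; see \cite{Li}, \cite{LS} and the introduction of \cite{LL}.
\item The group $\Mod(\Sigma)$ is of type $\mathrm{FP}_\infty$ for every $\Sigma$ \cite{Ha2}. Hence its cohomology commutes with tensoring by a flat module.
\end{itemize}

\subsection{Tautological classes}

Let $\cK=\C[\kappa_1,\kappa_2,\dots]$ with $\deg\kappa_i=2i$. The Miller--Morita--Mumford classes $\kappa_i=\int e^{i+1}$ define maps $\cK^t\rightarrow\mH^t(\Mod(\Sigma),\C)$ compatible with inclusions of subsurfaces. By Harer stability \cite{Ha1}, \cite{Wa} and \cite{MW}, these are isomorphisms when the genus is at least $3t$. We will study the map
\[\theta^t_\Sigma\colon\cK^t\otimes\cO(B(\Sigma))\longrightarrow\mH^t(\Mod(\Sigma),V(\Sigma)),\qquad\kappa\otimes f\mapsto\kappa\cdot\mu^*f.\]

Injectivity of maps of this kind is easy. Let $\Sigma'\subset\Sigma$ be a connected subsurface of genus $g'\geq1$, and let $N$ be the union of $\partial\Sigma$ and the closure of $\Sigma\setminus\Sigma'$. Call a local system on $N$, trivialized at the base points, \textit{admissible} if it has the prescribed holonomies on the fixed circles and its holonomies on the free circles lie in $B(\Sigma)$.

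\begin{lm}
\label{lm:injective}
\begin{enumerate}
\item Every admissible local system extends to $\Sigma$.
\item Let $R(\Sigma)\rightarrow Y$ be a map to a variety given by holonomies along paths in $N$. Suppose every point of $Y$ arises from an admissible local system. If $g'\geq 3t+1$, then $\cK^t\otimes\cO(Y)\rightarrow\mH^t(\Mod(\Sigma'),V(\Sigma))$ is injective.
\end{enumerate}
\end{lm}
\begin{proof}
Choose $\Sigma''$ in the interior of $\Sigma'$, of genus $g'-1$ and with one boundary circle. The cycles $\partial\Sigma'$ and $\partial\Sigma$ are homologous in $N$, so the product of the holonomies around $\partial\Sigma'$ lies in $G'$. Every element of $G'$ is a commutator, so the local system extends over the genus one surface $\Sigma'/\Sigma''$. Pulling back from $\Sigma/\Sigma''$ we get an extension $\rho\in R(\Sigma)$ which is fixed by $\Mod(\Sigma'')$. This proves (1).

Given $y\in Y$, choose such a $\rho$ over $y$. Restriction to $\Mod(\Sigma'')$ followed by evaluation at $\rho$ sends the image of $\sum\kappa_\alpha\otimes f_\alpha$ to
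\[\sum f_\alpha(y)\kappa_\alpha\in\mH^t(\Mod(\Sigma''),\C)=\cK^t.\]
As $y$ is arbitrary, (2) follows.
\end{proof}

\subsection{Invariant functions}

Let $K$ be a compact connected Lie group. Pickrell and Xia \cite[Theorems 2.1.4 and 3.1]{PX} proved that for $g\geq 1$ the group $\Mod_g$ acts ergodically on the connected components of almost every fiber of $\mu\colon K^{2g}\rightarrow [K,K]$. Let us derive the algebraic statement from this.

\begin{lm}
\label{lm:invariants}
For $g\geq1$ we have $V_g^{\Mod_g}=\mu^*\cO(G')$.
\end{lm}
\begin{proof}
The space $V_g$ is graded by the characters of $T^{2g}$, and every nontrivial character has an infinite $\Mod_g$-orbit. So we may assume that $G=G'$.

Let $f$ be invariant, let $K\subset G$ be a maximal compact subgroup, and let $\mathrm{vol}$ be an invariant volume form on $G$. By ergodicity $df\wedge\mu^*\mathrm{vol}$ vanishes along $K^{2g}$, which is Zariski dense in $X^g$. Thus $f$ belongs to the algebraic closure $L$ of $\C(G)$ in $\C(X^g)$. Let $Y\rightarrow G$ be the normalization of $G$ in $L$. It is finite and equivariant for conjugation, and $\mu$ factors through it because $X^g$ is normal.

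We show that $Y=G$ using the Gauss decomposition, in the spirit of \cite{EG}. Let $U^-HU^+\subset G$ be the big cell and let $n$ represent a Coxeter element. The map $t\mapsto tnt^{-1}n^{-1}$ is an isogeny of the maximal torus $H$. So
\[U^-\times H\times U^+\rightarrow U^-HU^+,\qquad (u^-,t,u^+)\mapsto u^-t\cdot nt^{-1}n^{-1}u^+\]
is finite \'etale. For regular $t$ there are unique $v^\pm\in U^\pm$, depending algebraically on $(u^-,t,u^+)$, with
\[u^-t=v^-t(v^-)^{-1},\qquad nt^{-1}n^{-1}u^+=v^+nt^{-1}n^{-1}(v^+)^{-1}.\]
The product above is then the commutator of $a=u^-t$ and $b=v^+n(v^-)^{-1}$. Sending $(u^-,t,u^+)$ to $(a,b,1,\dots,1)$, we see that a dense open subset of the \'etale cover maps to $Y$ over $G$. Hence $L$ is contained in the function field of the cover, and $Y$ is \'etale over the big cell.

The branch locus of $Y\rightarrow G$ is closed and invariant under conjugation. If it were nonempty, it would contain a semisimple element and hence would meet $H$. So it is empty, and $Y=G$ since $G$ is simply connected. Therefore $f$ is the pullback of a rational function on $G$. This function has no poles, because $\mu$ is surjective.
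\end{proof}

\begin{lm}
\label{lm:invariants2}
If $\Sigma$ has a free circle and genus $g\geq2$, then $\theta^0_\Sigma$ is bijective.
\end{lm}
\begin{proof}
Injectivity is a case of Lemma \ref{lm:injective}. Join the base point of a free circle to the other base points by arcs with disjoint interiors, and let $t_j$ be the holonomies along these arcs. The complement of a neighborhood of the arcs and of $\partial\Sigma$ is a copy of $\Sigma_g$. By Lemma \ref{lm:invariants} an invariant function has the form $F(c,t)$ with $c\in B(\Sigma)$.

Choose a simple closed curve which crosses the $j$-th arc once, misses the other arcs, and meets $\Sigma_g$ in a nonseparating arc. The Dehn twist along it preserves $c$ and the $t_i$ for $i\neq j$, and it replaces $t_j$ by $h^{\pm1}t_j$, where $h$ is the holonomy of the curve. Cutting $\Sigma_g$ along the curve leaves a surface of genus $g-1\geq1$, so by Lemma \ref{lm:injective}(1) the values $(c,t,h)$ are arbitrary. Hence $F$ does not depend on $t_j$.
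\end{proof}

\section{Stabilization}

\subsection{Tethered handles}
\label{sect:tethers}

Suppose a group $\Pi$ acts on a semisimplicial set $W$, transitively on the set $W^p$ of simplices with $p$ vertices for each $p$. Let $\Pi^p$ be the stabilizer of such a simplex, and put $W^0=\pt$, $\Pi^0=\Pi$. For a $\Pi$-module $V$ the augmented cochain complex of $W$ gives a spectral sequence
\begin{equation}
\label{eq:ss}
E_1^{p,t}=\mH^t(\Pi,\Map(W^p,V))\cong\mH^t(\Pi^p,V).
\end{equation}
If $W$ is $k$-connected, it converges to zero in total degrees $p+t\leq k+1$.

By a \textit{tethered handle} in $\Sigma$ we mean a tethered chain in the sense of Hatcher and Vogtmann \cite{HV}. This is a pair of simple closed curves crossing once, together with an arc joining it to a chosen boundary circle next to the base point. A tethered handle determines two based loops, and so a holonomy map $R(\Sigma)\rightarrow X$.

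Isotopy classes of systems of disjoint tethered handles, ordered along the boundary, form a semisimplicial set. It is $(g-3)/2$-connected, where $g$ is the genus \cite[Proposition 5.5]{HV}. The group $\Mod(\Sigma)$ is transitive on systems of $p$ handles. The stabilizer is the mapping class group of the complement, which has genus $g-p$ and the same number of boundary circles as $\Sigma$; see \cite{HV} and \cite{RWW}.

\subsection{The Koszul complex}

Fix $t$ and write $N_g=N^t_g=\mH^t(\Mod_g,V_g)$. This is an $\cO(G')$-module via $\mu$. Restriction to the first $g-h$ handles gives a map
\[N_g\longrightarrow\mH^t(\Mod_{g-h},V_g)=N_{g-h}\otimes V_h.\]
It factors through the cohomology of $\Mod_{g-h}\times\Mod_h$, so for $h\geq 1$ its image lies in
\begin{equation}
\label{eq:coaction}
N_{g-h}\otimes V_h^{\Mod_h}=N_{g-h}\otimes\cO(G').
\end{equation}
Taking $h=1$ and evaluating at $c\in G'$ we get operators $r(c)\colon N_g\rightarrow N_{g-1}$. The \textit{stabilization map} is $U=r(1)$. Taking $h=2$ we find that $r(c')r(c)$ depends only on $c'c$:
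\begin{equation}
\label{eq:product}
r(c')r(c)=U\,r(c'c)=r(c'c)\,U.
\end{equation}

Consider \eqref{eq:ss} for the tethered handles in $\Sigma_g$ and the module $V_g$, using the last $p$ handles as the standard simplex. Its $t$-th row is a complex $C_g^\bullet$ with $C^p_g=N_{g-p}\otimes\cO(X^p)$. We regard its elements as functions $\phi\colon X^p\rightarrow N_{g-p}$.

Let us compute the differential. Write $c_i=\mu(x_i)$. The half twist of two adjacent handles acts by $(x_i,x_{i+1})\mapsto(c_ix_{i+1}c_i^{-1},x_i)$. If we omit the $i$-th of the last $p+1$ handles, the remaining ones are brought to standard position by a product of half twists, which commutes with $\Mod_{g-p-1}$ and acts by
\[(x_1,\dots,x_{p+1})\mapsto(w_ix_iw_i^{-1},x_1,\dots,\widehat{x_i},\dots,x_{p+1}),\qquad w_i=c_1\cdots c_{i-1}.\]
Therefore
\begin{equation}
\label{eq:d}
(d\phi)(x_1,\dots,x_{p+1})=\sum_{i=1}^{p+1}(-1)^{i-1}r(w_ic_iw_i^{-1})\,\phi(x_1,\dots,\widehat{x_i},\dots,x_{p+1}).
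\end{equation}
This is an analog of the complex used in \cite[Section 4]{EVW}, and the next two lemmas follow the pattern of the argument there.

\begin{lm}
\label{lm:exact}
If both maps $N_{g-p+1}\xrightarrow{U}N_{g-p}\xrightarrow{U}N_{g-p-1}$ are bijective, then $C_g^\bullet$ is exact at $C^p_g$.
\end{lm}
\begin{proof}
Define $s\colon C^p_{g+1}\rightarrow C^{p-1}_g$ by inserting $(1,1)\in X$ as the first argument. Formula \eqref{eq:d} gives $sd+ds=U$; in particular $U$ commutes with $d$. Let $\phi\in C^p_g$ be a cocycle and write $\phi=U\psi$. Then $Ud\psi=0$, so $d\psi=0$, and hence $\phi=ds\psi$.
\end{proof}

\begin{lm}
\label{lm:stable}
Let $g\geq3$. If $C^\bullet_g$ and $C^\bullet_{g-1}$ are exact at $p=0$ and $p=1$, then $U\colon N_g\rightarrow N_{g-1}$ is bijective.
\end{lm}
\begin{proof}
By \eqref{eq:d}, exactness implies the following for $k=g-1$ and $k=g$. If $\psi\in N_{k-1}\otimes\cO(G')$ is such that $r(c')\psi(c)$ depends only on $c'c$, then there is a unique $\xi\in N_k$ with $\psi(c)=r(c)\xi$ for all $c$.

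Suppose $U\xi=0$. By \eqref{eq:product} we have $r(c')r(c)\xi=0$ for all $c,c'$. Applying uniqueness twice we get $\xi=0$.

Now let $\eta\in N_{g-1}$. For fixed $c$, the element $r(c'')r(c'c)\eta$ depends only on $c''c'$. So there is a unique $\psi(c)\in N_{g-1}$ with
\[r(c')\psi(c)=r(c'c)\eta\qquad\text{for all }c'.\]
Tensoring $C^\bullet_{g-1}$ with $\cO(G')$ shows that $\psi\in N_{g-1}\otimes\cO(G')$, and uniqueness gives $\psi(1)=\eta$. The displayed expression depends only on $c'c$, so $\psi(c)=r(c)\xi$ for some $\xi\in N_g$. Then $U\xi=\eta$.
\end{proof}

\begin{thm}
\label{thm:stability}
The map $U\colon N^q_g\rightarrow N^q_{g-1}$ is bijective for $g\geq4q+2$. The stable module $N^q=N^q_{4q+1}$ is a quasi-coherent sheaf on $G'$ equivariant for right translations. In particular, it is a free $\cO(G')$-module.
\end{thm}
\begin{proof}
The case $q=0$ of the first statement is Lemma \ref{lm:invariants}. Let $q\geq1$ and $g\geq4q+1$, and assume the statement in degrees $t<q$. If $t<q$ and $p\leq q-t+2$, then
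\[g-p\geq3q+t-1\geq4t+2,\]
so $E_2^{p,t}=0$ by Lemma \ref{lm:exact}. These groups include the targets of all higher differentials leaving $E_2^{0,q}$ and $E_2^{1,q}$, and no higher differential enters these two terms. Since $(g-3)/2\geq q$, the spectral sequence converges to zero in total degrees $\leq q+1$. Hence the $q$-th row is exact at $p=0,1$ for all $g\geq 4q+1$, and Lemma \ref{lm:stable} applies.

By \eqref{eq:coaction} and \eqref{eq:product}, the operators $\tau(c)=r(c)U^{-1}$ define an algebraic action of $G'$ on $N^q$. For $f\in\cO(G')$ we have $\tau(c)(f\xi)=f_c\,\tau(c)\xi$, where $f_c(x)=f(xc)$. This is the equivariant structure, and it gives $N^q\cong\cO(G')\otimes(N^q)^{G'}$.
\end{proof}

\section{Stable cohomology}

The map $\theta^q\colon\cK^q\otimes\cO(G')\rightarrow N^q$ is a map of equivariant sheaves. To prove that it is bijective, it is therefore enough to compute the fiber of $N^q$ at $1\in G'$.

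\subsection{Acyclic prestacks}

In this section a prestack is a functor from finitely generated commutative $\C$-algebras to spaces; no sheafification is applied. For a prestack $Y$ and a vector space $W$ put
\[\RG(Y,W)=\lim_{\Spec A\rightarrow Y}A\otimes W.\]
Its cohomology $\mH^*(Y,W)$ lies in nonnegative degrees. We write $\mH^*(Y)$ when $W=\C$, and $\widetilde{\mH}^*(Y)$ for the reduced cohomology of a pointed prestack. For a constant prestack this is singular cohomology.

\begin{defn}
A map of prestacks is an \textit{$\cO$-equivalence} if it induces isomorphisms on $\mH^*(-,W)$ for all $W$. A prestack $Y$ is \textit{acyclic} if $Y\rightarrow\pt$ is an $\cO$-equivalence. It is \textit{tame} if $\mH^*(Y)\otimes W\rightarrow\mH^*(Y,W)$ is bijective for all $W$.
\end{defn}

Tameness passes to retracts and along $\cO$-equivalences. The identity $\RG(\Spec A\times Y,W)=\RG(Y,A\otimes W)$ shows that a product of two tame prestacks is tame and satisfies the K\"unneth formula.

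It follows that if $Y$ is a tame group prestack, then $\B Y$ is tame and there is a first quadrant spectral sequence $E_1^{s,*}=\widetilde{\mH}^*(Y)^{\otimes s}\Rightarrow\mH^*(\B Y)$. If $\widetilde{\mH}^i(Y)=0$ for $i<d$, where $d\geq 1$, the $s$-th column begins in total degree $s(d+1)$. Hence
\begin{equation}
\label{eq:deloop}
\widetilde{\mH}^i(\B Y)=0\ \text{ for } i\leq d,\qquad\mH^{d+1}(\B Y)\stackrel{\sim}\rightarrow\mH^d(Y),
\end{equation}
the isomorphism being the cohomology suspension.

\subsubsection{Example}

The cohomology of the prestack $A\mapsto\B(G(A))$ is the cohomology of $G$ as an algebraic group. So $\B G$ is acyclic, and this is the point where reductivity is essential. By \eqref{eq:deloop}, $\B^nT$ is acyclic for all $n\geq1$.

\subsubsection{}

Let $\MT$ be the Thom spectrum of the negative of the tautological plane bundle over $\B\mathrm{SO}(2)$. Its lowest homotopy group is $\pi_{-2}=\Z$. Put
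\[E(A)=\MT\wedge\B(G(A)),\qquad Y_G=\Omega^\infty E.\]

\begin{lm}
\label{lm:acyclic}
If $Y_G$ is tame and $\mH^0(Y_G)=\C$, then $Y_G$ is acyclic.
\end{lm}
\begin{proof}
For a functor $F$ from algebras to spectra, let $\Hom(F,\cO)$ be the spectrum of maps to the Eilenberg--MacLane functor of $A\mapsto A$. If $F$ is connective, then $F=\colim_n\Sigma^{-n}\Sigma^\infty\B^n\Omega^\infty F$, so
\begin{equation}
\label{eq:stablehom}
\Hom(F,\cO)=\lim_n\widetilde{\RG}(\B^n\Omega^\infty F)[n].
\end{equation}

Since $\B G$ is acyclic, $\Hom(E,\cO)=0$. The only negative homotopy group of $E(A)$ is
\[\pi_{-1}E(A)=G(A)^{ab}=G'(A)^{ab}\times T(A).\]
The map $\mu\colon X^2\rightarrow G'$ is faithfully flat, so every element of $G'(A)$ is fppf locally a product of commutators. Thus the first factor has zero fppf sheafification, and by flat descent for $\cO$ it is killed by $\Hom(-,\cO)$. The second factor is killed as well, by \eqref{eq:stablehom} and the acyclicity of $\B^nT$. We conclude that $\Hom(\tau_{\geq0}E,\cO)=0$.

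Suppose $d\geq1$ is the smallest degree with $\widetilde{\mH}^d(Y_G)\neq0$. Applying \eqref{eq:deloop} repeatedly, we see that for $F=\tau_{\geq0}E$ the terms of the tower \eqref{eq:stablehom} have no cohomology below degree $d$, and that the transition maps are isomorphisms in degree $d$. So $\Hom(\tau_{\geq0}E,\cO)$ has cohomology $\mH^d(Y_G)\neq0$ in degree $d$, a contradiction.
\end{proof}

\subsection{Group completion}

We will verify the hypotheses of Lemma \ref{lm:acyclic} by means of stability. For this we need a version of the group completion theorem \cite{MS} for $\cO$-equivalences. Let $M$ be a monoid prestack, $M^\gp=\Omega\B M$, and $u\in M(\C)$. Put
\[Z=\colim(M\xrightarrow{\cdot u}M\xrightarrow{\cdot u}\cdots).\]
The monoid $M$ acts on $Z$ on the left. As $u$ is invertible in $M^\gp$, we have a map $Z\rightarrow M^\gp\times_MZ\simeq M^\gp$, where $\times_M$ denotes the two-sided bar construction.

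\begin{lm}
\label{lm:completion}
Suppose that for every $A$ and $m\in M(A)$ the induced self-map of $\Spec A\times Z$ is an $\cO$-equivalence. Then $Z\rightarrow M^\gp$ is an $\cO$-equivalence.
\end{lm}
\begin{proof}
Fix $W$. For a prestack $Y$ let $\cH(Y)$ be the functor $A\mapsto\RG(\Spec A\times Y,W)$. This is the internal mapping object from $Y$ to $\cO\otimes W$, so $\cH$ takes colimits to limits. By assumption $M$ acts on $\cH(Z)$ by automorphisms, so the action extends to $M^\gp$.

Restriction of actions from $M^\gp$ to $M$ is fully faithful, since $M^\gp\times_MM^\gp\simeq M^\gp$. Its right adjoint is the internal coinduction $\Map_M(M^\gp,-)$. Hence the counit is an equivalence on every object whose action extends to $M^\gp$. In particular
\[\cH(M^\gp\times_MZ)=\Map_M(M^\gp,\cH(Z))\longrightarrow\cH(Z)\]
is an equivalence. It remains to evaluate at $A=\C$.
\end{proof}

\subsection{Surfaces in $\B G$}

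For a connected pointed space $P$, boundary connected sum makes
\[M(P)=\coprod_{g\geq0}\Map\bigl((\Sigma_g,\partial\Sigma_g),(P,*)\bigr)/\Diff(\Sigma_g,\partial\Sigma_g)\]
into a monoid. A strict model, functorial in $P$, is the endomorphism monoid of a circle in the cobordism category $\mathcal{C}^\bullet_\theta$ of \cite{GRW} for the tangential structure $\B\mathrm{SO}(2)\times P\rightarrow\B\mathrm{O}(2)$. Theorems A and B of \cite{GRW}, together with \cite{GMTW}, give the following. Note that $P$ is not required to be simply connected.

\begin{thm}[\cite{GRW}]
\label{thm:GRW}
There is an equivalence $M(P)^\gp\simeq\Omega^\infty(\MT\wedge P_+)$, natural in $P$.
\end{thm}

Take $P=\B(G(A))$, and let $R^0_g=\mu^{-1}(1)\subset X^g$. The mapping space above is then equivalent to the set $R^0_g(A)$, and the components of the diffeomorphism group are contractible. We obtain a monoid prestack $M$ with
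\[M(A)\simeq\coprod_{g\geq0}R^0_g(A)/\Mod_g,\qquad M^\gp\simeq\Omega^\infty\MT\times Y_G.\]
Let $u$ be the trivial local system on $\Sigma_1$. Then $Z=\coprod_{n\in\Z}Z_n$ is graded by the genus, and each $Z_n$ is equivalent to $\colim_gR^0_g/\Mod_g$.

\begin{lm}
\label{lm:Z}
The prestack $Z_0$ is tame, and $\mH^q(Z_0)$ is the fiber of $N^q$ at $1\in G'$. The hypothesis of Lemma \ref{lm:completion} holds for $M$.
\end{lm}
\begin{proof}
For $g\geq2$ the flatness of $\mu$ gives
\[\RG(\Mod_g,\cO(R^0_g))\simeq\RG(\Mod_g,V_g)\otimes^{\mathrm{L}}_{\cO(G')}\C.\]
The module $\C$ has Tor-dimension $\dim G'$. For large $g$ the modules $N^t_g$ with $t\leq q+\dim G'$ are stable and free by Theorem \ref{thm:stability}. Hence for large $g$ and all $W$
\[\mH^q(R^0_g/\Mod_g,W)=(N^q\otimes_{\cO(G')}\C)\otimes W,\]
compatibly with stabilization. Passing to the limit proves the first statement.

Let $m\in R^0_h(A)$. It maps $\Spec A\times Z_n$ to $\Spec A\times Z_{n+h}$. The effect on cohomology is induced by the map $A\otimes N^q_{h+g}\rightarrow A\otimes N^q_g$ which restricts to the last $g$ handles and evaluates the first $h$ handles at $m$. As in \eqref{eq:coaction}, this map depends only on $\mu(m)=1$, so we may replace $m$ by the trivial local system. A product of half twists moves the $h$ trivial handles to the right without changing the other holonomies, and it acts trivially on $N^q_{h+g}$. So our map is $U^h$, which is bijective for large $g$.
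\end{proof}

By Lemma \ref{lm:completion} we now have an $\cO$-equivalence
\[Z_0\longrightarrow\Omega_0^\infty\MT\times Y_G.\]
The prestack $Y_G$ is a retract of the target, so it is tame. Moreover $\mH^0(Y_G)=\C$, since $N^0=\cO(G')$ has a one-dimensional fiber. By Lemma \ref{lm:acyclic} $Y_G$ is acyclic. Therefore pullback along $Z_0\rightarrow\Omega^\infty_0\MT$ is an isomorphism
\[\cK=\mH^*(\Omega^\infty_0\MT)\stackrel{\sim}\longrightarrow\mH^*(Z_0).\]
By naturality with respect to $G\rightarrow 1$, it sends $\kappa_i$ to the usual tautological class. So it is the fiber of $\theta$ at $1\in G'$, and we have proved the following.

\begin{thm}
\label{thm:one}
For $g\geq4q+1$ the map $\cK^q\otimes\cO(G')\rightarrow\mH^q(\Mod_g,\cO(G^{2g}))$ is an isomorphism.
\end{thm}

\section{Gluing and reduction}

\subsection{A descent lemma}

Let us return to the spectral sequence \eqref{eq:ss}, with $\Pi$ the mapping class group of a subsurface of $\Sigma$ and $V=V(\Sigma)$. Suppose we are given varieties $B$ and $F\neq\varnothing$, a $\Pi$-invariant map $R(\Sigma)\rightarrow B$, and a map $R(\Sigma)\rightarrow F$ for each vertex of $W$, depending equivariantly on the vertex. These define maps
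\[\theta^{p,t}\colon\cK^t\otimes\cO(B\times F^p)\longrightarrow E_1^{p,t}.\]
They commute with the differentials, where on the left we take the alternating sum of the pullbacks along the projections omitting one factor $F$. The complex on the left is exact, since a point of $F$ gives a contracting homotopy.

\begin{lm}
\label{lm:descent}
Suppose $W$ is $(q-1)$-connected and that for $t\leq q$ the map $\theta^{p,t}$ is
\begin{itemize}
\item surjective if $p\geq1$ and $p+t\leq q+1$,
\item injective if $p+t\leq q+2$.
\end{itemize}
Then $\theta^{0,q}$ is bijective.
\end{lm}
\begin{proof}
Let $p\geq1$ and $p+t=q+1$. A cocycle in $E_1^{p,t}$ has the form $\theta(v)$. Then $\theta(dv)=0$, so $dv=0$ and $v=dw$. Thus every such cocycle equals $d\theta(w)$ for some $w$.

In particular, all higher differentials leaving $E_2^{0,q}$ vanish. By the connectivity of $W$ we get $E_2^{0,q}=0$, that is, $d$ is injective on $E_1^{0,q}$. For $\xi\in E_1^{0,q}$ we have just seen that $d\xi=d\theta(w)$, so $\xi=\theta(w)$.
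\end{proof}

\subsection{Several boundary circles}

\begin{lm}
\label{lm:free}
If $\Sigma$ has a free circle and genus $g\geq4q+2$, then $\theta^q_\Sigma$ is bijective.
\end{lm}
\begin{proof}
We use induction on $q$ and then on the number $n$ of boundary circles. The case $q=0$ is Lemma \ref{lm:invariants2}, and the case $n=1$ is Theorem \ref{thm:one}. So let $q\geq1$, let $\partial_1$ be a free circle and let $\partial_2$ be any other circle.

Let $W$ be the ordered arc complex $\mathcal{O}^2(\Sigma)$ of \cite[Section 2]{Wa}, whose simplices are compatibly ordered nonseparating systems of arcs joining the base points of $\partial_1$ and $\partial_2$. It is $(g-2)$-connected, and $\Mod(\Sigma)$ is transitive on systems of $p$ arcs. Let $N_p$ be a regular neighborhood of $\partial_1\cup\partial_2$ and $p\geq1$ such arcs, and let $\Sigma^p$ be the closure of its complement. Then $\Sigma^p$ has genus $g-p+1$ and $n+p-2$ boundary circles, and the stabilizer of the system is $\Mod(\Sigma^p)$. We declare the $p$ new circles of $\Sigma^p$ to be free.

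We apply Lemma \ref{lm:descent} with $B=B(\Sigma)$ and $F=G$, using the holonomies along the arcs. If $t\leq q$ and $p+t\leq q+2$, then the relevant genus is at least $3q+t+1\geq 3t+1$. So injectivity follows from Lemma \ref{lm:injective}.

Now let $p\geq1$ and $p+t\leq q+1$. The map $\theta^t_{\Sigma^p}$ is bijective by induction. Indeed, if $t=q$, then $p=1$ and $\Sigma^1$ has genus $g$ and $n-1$ circles; if $t<q$, the genus is at least $g-q+t\geq4t+2$.

To compare $V(\Sigma^p)$ with $V(\Sigma)$, let $R^+$ be defined as $R(\Sigma)$, but with additional trivializations at the $p$ new base points. Joining these to $\partial_1$ inside $N_p$ we get $R^+\cong R(\Sigma)\times G^p$. On the other hand, $N_p$ retracts onto a graph consisting of its boundary circles other than $\partial_1$ and some arcs between base points. No condition is imposed on $\partial_1$, so $R^+\cong R(\Sigma^p)\times G^m$ for some $m$. In both decompositions the extra coordinates are holonomies along paths in $N_p$, so $\Mod(\Sigma^p)$ acts trivially on them.

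By the second decomposition, $\mH^t(\Mod(\Sigma^p),\cO(R^+))$ is spanned by products of elements of $\cK^t$ with functions of holonomies along paths in $N_p\cup\partial\Sigma$. By the first, setting the $p$ extra coordinates equal to $1$ is a split equivariant surjection $\cO(R^+)\rightarrow V(\Sigma)$. So the same holds for $\mH^t(\Mod(\Sigma^p),V(\Sigma))$, now with paths between the base points of $\Sigma$. Such paths are words in the boundary circles and the $p$ arcs. Hence $\theta^{p,t}$ is surjective.
\end{proof}

\subsection{Reduction}

It remains to fix the last circle. Taking the derived fiber of the moment map, as in Lemma \ref{lm:Z}, would cost $\dim G'$ degrees. We avoid this loss by first removing two handles.

\begin{lm}
\label{lm:fixed}
If all circles of $\Sigma$ are fixed and $g\geq4q+4$, then $\theta^q_\Sigma$ is bijective.
\end{lm}
\begin{proof}
Choose a boundary circle, with label $z$. For $j\geq1$ let $\Sigma^j$ be the complement of a neighborhood of this circle and of $j$ handles tethered to it, with the new circle declared free. Put $\Sigma^0=\Sigma$. The holonomies of the handles give maps
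\[\theta_j^t\colon\cK^t\otimes\cO(X^j)\longrightarrow\mH^t(\Mod(\Sigma^j),V(\Sigma)).\]
We have $R(\Sigma)=R(\Sigma^j)\times_{G'}X^j$, where $X^j\rightarrow G'$ is $z\mu^{-1}$. For $j\geq2$ this map is flat. So by flat base change and Lemma \ref{lm:free}, $\theta^t_j$ is bijective if $j\geq2$ and $g-j\geq4t+2$. This inequality holds whenever $j\geq2$ and $j+t\leq q+2$, because then $4t+2+j\leq 4q+10-3j\leq g$.

By Lemma \ref{lm:injective}, $\theta^t_j$ is injective for $t\leq q$ and $j+t\leq q+3$, since then $g-j\geq3q+t+1\geq3t+1$.

Apply Lemma \ref{lm:descent} to the tethered handles in $\Sigma^1$, with $B=F=X$, so that $\theta^{p,t}=\theta^t_{p+1}$. The complex is $2q$-connected, and we have checked the other hypotheses. So $\theta_1^q$ is bijective, and the same argument applies to $\theta^t_1$ for $t<q$. Now apply Lemma \ref{lm:descent} to the tethered handles in $\Sigma$, with $B=\pt$ and $F=X$, so that $\theta^{p,t}=\theta^t_p$. It shows that $\theta^q_0=\theta^q_\Sigma$ is bijective.
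\end{proof}

\subsection{Reductive groups}
\label{sect:reductive}

Let $G$ be any connected reductive group. Write $G=\widetilde{G}/\Lambda$, where $\widetilde{G}=G'\times T$ is as before and $\Lambda$ is finite and central. The framed $\Lambda$-local systems on $\Sigma$ with trivial holonomy around the fixed circles form a finite group acting on $R_{\widetilde{G}}(\Sigma)$. We define $R(\Sigma)$ to be the quotient. The two cases of interest are the following.
\begin{itemize}
\item All circles are free. Then $R(\Sigma)$ is the variety of framed $G$-local systems, the quasi-Hamiltonian space attached to $\Sigma$ in \cite{AMM}.
\item $G$ is semisimple and all $m$ circles are fixed, with labels $z,1,\dots,1$, where $z\in\Lambda=\pi_1(G)$. Then $R(\Sigma)$ is the scheme of $G$-local systems of type $z$ on the corresponding closed surface, trivialized at $m$ points.
\end{itemize}

Averaging over the finite group exhibits $V(\Sigma)=\cO(R(\Sigma))$ as a $\Mod(\Sigma)$-equivariant direct summand of $V_{\widetilde{G}}(\Sigma)$. So Lemmas \ref{lm:free} and \ref{lm:fixed} give the following theorem.

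\begin{thm}
\label{thm:main}
Let $G$ be a connected reductive group and $\Sigma$ a marked surface of genus $g\geq4q+4$. Then the cup product
\[\cK^q\otimes V(\Sigma)^{\Mod(\Sigma)}\longrightarrow\mH^q(\Mod(\Sigma),V(\Sigma))\]
is an isomorphism. If $G=G'\times T$, the ring of invariants is $\mu^*\cO(B(\Sigma))$. If there are no free circles, it is $\C$ for every $G$.
\end{thm}

\section{Differential forms on character stacks}

From now on $G$ is semisimple, $S$ is a closed oriented surface of genus $g\geq2$, and $D=\Diff^+(S)$. Fix $z\in\pi_1(G)$ and write $\Loc=\Loc^z_G(S)$ and $\cM=[\Loc/D]$. Recall that the components of $D$ are contractible.

The derived stack $\Loc_G(S)$ is the quasi-Hamiltonian reduction $[G^{2g}/G]\times_{[G/G]}[\pt/G]$; see \cite[Section 4]{Sa}. Since $\mu$ is flat, it is the quotient of a classical affine scheme by $G$. In particular, vector bundles on it have no higher cohomology.

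\subsection{Marked points}

Let $E_1,\dots,E_p$ be finite-dimensional representations of $G$. They define a $D$-equivariant local system $\cF$ of vector spaces on $S^p$ with fibers
\[\cF_{(s_1,\dots,s_p)}=\Gamma(\Loc,\ev_{s_1}^*E_1\otimes\dots\otimes\ev_{s_p}^*E_p).\]
Let $S^{[p]}\subset S^p$ be the subset of distinct points, and let $e_i\in\mH^2_D(S^p)$ be the Euler class of the $i$-th factor. Harer stability and \cite{MW} imply that $\cK[e_1,\dots,e_p]\rightarrow\mH^*_D(S^{[p]},\C)$ is an isomorphism in degrees $\leq g/3$; see \cite{Lo}.

\begin{lm}
\label{lm:config}
For $p\geq0$ and $g\geq4n+4$ the map
\[\cK[e_1,\dots,e_p]\otimes E_1^G\otimes\dots\otimes E_p^G\longrightarrow\mH^*_D(S^{[p]},\cF)\]
is an isomorphism in degrees $\leq n$.
\end{lm}
\begin{proof}
First let $p\geq1$. Let $\Sigma$ be $S$ with $p$ disks removed, all circles being fixed with labels $z,1,\dots,1$. The Borel construction of $S^{[p]}$ is the classifying space of $\Pi_p=\Mod(\Sigma)/\Z^p$, the quotient by the boundary twists. The local system $\cF$ corresponds to the $\Pi_p$-module
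\[(V(\Sigma)\otimes E_1\otimes\dots\otimes E_p)^{G^p}.\]

Put $Q=V(\Sigma)/\C$. The inclusion $\C\rightarrow V(\Sigma)$ is bijective on $\mH^q(\Mod(\Sigma),-)$ for $q\leq n$ by Theorem \ref{thm:main}. It is injective for $q=n+1$ by Lemma \ref{lm:injective} applied to $\widetilde{G}$. So $\mH^q(\Mod(\Sigma),Q)=0$ for $q\leq n$.

Divide by the central boundary twists one at a time. At each step the Gysin sequence shows that multiplication by the Euler class maps $\mH^{q-2}$ of the quotient group onto $\mH^q$ for $q\leq n$, so these groups vanish. Thus $\mH^q(\Pi_p,Q)=0$ for $q\leq n$. The same holds for the direct summand $(Q\otimes\bigotimes E_i)^{G^p}$ of $Q\otimes\bigotimes E_i$. This proves the claim for $p\geq 1$.

For $p=0$ we need the vanishing of $\mH^q(\B D,\cO(\Loc)/\C)$ for $q\leq n$. This group injects into $\mH^q(\Pi_1,\cO(\Loc)/\C)$ because $\int_Se=2-2g\neq0$, and we have just seen that the latter is zero.
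\end{proof}

We add the diagonals following Looijenga \cite{Lo}. A partition $\pi$ of $\{1,\dots,p\}$ defines a diagonal embedding $\Delta_\pi\colon S^\pi\rightarrow S^p$ of codimension $2(p-|\pi|)$. For a block $I\in\pi$ put $E_I=\bigotimes_{i\in I}E_i$. The restriction of $\cF$ to $S^\pi$ is the local system attached to the representations $E_I$.

\begin{lm}
\label{lm:diagonals}
For $g\geq4n+4$ the Gysin maps give an isomorphism in degrees $\leq n$
\[\bigoplus_\pi\Bigl(\cK\otimes\bigotimes_{I\in\pi}\C[e_I]\otimes E_I^G\Bigr)[2|\pi|-2p]\xrightarrow{\ \sum\Delta_{\pi*}\ }\mH^*_D(S^p,\cF).\]
\end{lm}
\begin{proof}
Let $O_k\subset S^p$ be the open set of tuples with at least $k$ distinct entries. We show by descending induction on $k$ that the summands with $|\pi|\geq k$ map isomorphically to $\mH^*_D(O_k,\cF)$ in degrees $\leq n$. The case $k=p$ is Lemma \ref{lm:config}. In general there is a long exact sequence
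\[\cdots\rightarrow\bigoplus_{|\pi|=k}\mH_D^{*-2(p-k)}(S^{[\pi]},\cF)\rightarrow\mH^*_D(O_k,\cF)\rightarrow\mH^*_D(O_{k+1},\cF)\rightarrow\cdots.\]
By induction all classes of degree $\leq n$ on $O_{k+1}$ extend to $S^p$. So the sequence is short exact in these degrees, and its first term is given by Lemma \ref{lm:config}.
\end{proof}

\subsection{Transgression}

The complex of closed forms on $\Loc\times S_\B$ is the tensor product of the complex of closed forms on $\Loc$ with the cochains on $S$. Pullback along $\ev\colon\Loc\times S_\B\rightarrow\B G$ and integration over $S$ are $D$-equivariant. So for $c\in\Sym^m(\g^*)^G$ we obtain a closed $m$-form $\kappa_{i,c}=\int_Se^i\ev^*c$ of degree $m+2i-2$ on $\cM$. Let
\[\cK_G=\Sym\Bigl(\bigoplus_{m+i\geq2}e^i\otimes\Sym^m(\g^*)^G\Bigr)\]
be the bigraded polynomial ring in which $e^i\otimes c$ has bidegree $(m,m+2i-2)$. Its part of weight $m=0$ is $\cK$. There are no generators with $m=1$, since $(\g^*)^G=0$.

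Let us express forms on $\cM$ in terms of the local systems $\cF$. The tangent complex of the mapping stack is $\bT=C^*(S,\ev^*\g)[1]$. By Poincar\'e duality we have, $D$-equivariantly,
\[\bL\simeq C_*(S,\ev^*\g^*)[-1]\simeq C^*(S,\ev^*\g^*)[1].\]
Hence $\wedge^p\bL\simeq\Sym^p(C^*(S,\ev^*\g^*))[p]$. Taking $E_1=\dots=E_p=\g^*$, the K\"unneth formula gives
\begin{equation}
\label{eq:forms}
\mH^q(\cM,\wedge^p\bL_\cM)\cong\mH^{p+q}_D(S^p,\cF)^{\mathfrak{S}_p},
\end{equation}
and the wedge product corresponds to the symmetrized cross product.

For $s\in S$ the codifferential $\ev_s^*\bL_{\B G}=\ev_s^*\g^*[-1]\rightarrow\bL$ is induced by the inclusion of the point $s$ into the chains on $S$. So $\ev_s^*c$ is the chain on $S^m$ supported at $(s,\dots,s)$ with coefficient $c$, where $c$ is viewed as a symmetric tensor. Integrating over $s$ gives the small diagonal $\Delta$ with coefficient $c$. Therefore, up to a nonzero normalization, $\kappa_{i,c}$ corresponds under \eqref{eq:forms} to $\Delta_*(e^ic)$.

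Now take $\mathfrak{S}_p$-invariants on the left-hand side of Lemma \ref{lm:diagonals}. All classes have even degree, and permutations preserve the orientations of the normal bundles of the diagonals, so no signs occur. A block of size $m$ contributes $\C[e]\otimes\Sym^m(\g^*)^G$, and $k$ blocks of that size contribute the $k$-th symmetric power of this space. Summing over $p$ we obtain exactly $\cK_G$, with the monomials mapping to the corresponding products of the $\kappa_{i,c}$. This proves the first part of the following theorem.

\begin{thm}
\label{thm:forms}
Let $G$ be semisimple, $z\in\pi_1(G)$ and $g\geq4n+4$.
\begin{enumerate}
\item For $p+q\leq n$ transgression gives an isomorphism
\[\cK_G^{p,q}\stackrel{\sim}\longrightarrow\mH^q(\cM,\wedge^p\bL_\cM).\]
\item For $p+q\leq n$ it gives an isomorphism
\[\bigoplus_{j\geq0}\cK_G^{p+j,q-j}\stackrel{\sim}\longrightarrow\mH^0(\Omega^{p,cl}(\cM,q)).\]
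\end{enumerate}
In both statements $q$ may be negative.
\end{thm}
\begin{proof}
It remains to prove (2). The complex $\Omega^{p,cl}(\cM,-p)$ has a complete decreasing filtration with graded pieces $\RG(\cM,\wedge^k\bL_\cM)[-k]$ for $k\geq p$. Choose closed representatives for a basis of monomials in $\cK_G$ of weight $\geq p$ and total degree $\leq n$. They define a filtered map to this complex from a finite-dimensional complex with zero differential. By (1), the graded pieces of the cone have cohomology only in degrees $>n$. Since the filtration is complete, the same is true of the cone.
\end{proof}

\subsubsection{Example}

For $p=0$ the theorem computes the cohomology of the mapping class group of $S$ with coefficients in $\cO(\Loc)$, the ring of functions on the character variety of type $z$. It equals $\cK^q$ for $g\geq4q+4$. Thus, for every semisimple $G$, the group $\mH^1$ vanishes for $g\geq8$, and $\mH^2$ is spanned by $\kappa_1$ for $g\geq12$.

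\subsection{Symplectic structures and rigidity}

\begin{cor}
For $g\geq12$ transgression is an equivalence of spaces
\[\Symp(\B G,2)\stackrel{\sim}\longrightarrow\Symp(\Loc^z_G(S),0)^{hD}.\]
\end{cor}
\begin{proof}
A generator of $\cK_G$ has total degree $2(m+i-1)\geq2$. For generators of positive weight, equality holds only if $m=2$ and $i=0$. So by Theorem \ref{thm:forms}(2) with $n=2$, the space of closed two-forms of degree zero on $\cM$ is the discrete set $\Sym^2(\g^*)^G$. This is also the space of closed two-forms of degree two on $\B G$.

The form $\kappa_{0,c}$ induces the map $C^*(S,\ev^*\g)\rightarrow C^*(S,\ev^*\g^*)$ given by $c\colon\g\rightarrow\g^*$. It is an equivalence if $c$ is nondegenerate. Otherwise the kernel of $c$ is a nonzero ideal $\mathfrak{a}$, and the map vanishes on the summand $C^*(S,\ev^*\mathfrak{a})$. This summand is nonzero, as its Euler characteristic is $(2-2g)\dim\mathfrak{a}$.
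\end{proof}

\begin{cor}
For $g\geq4q+8$ we have $\mH^q(\cM,\bT_\cM)=0$. In particular, for $g\geq12$ every deformation of $\Loc^z_G(S)$ together with its $D$-action over a local Artinian $\C$-algebra is trivial.
\end{cor}
\begin{proof}
The transgression of the Killing form identifies $\bT_\cM$ with $\bL_\cM$, and $\cK_G$ has no elements of weight one. This gives the vanishing. The isomorphism classes of lifts of the trivial deformation along a small extension of Artinian algebras form a torsor under $\mH^1(\cM,\bT_\cM)$. The last statement follows by induction on the length.
\end{proof}

\end{document}
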